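\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\brak}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Nonlinear Landau damping in a uniform magnetic field\\ for exponentially long times}
\author{Claude}
\date{Autonomous unpublished manuscript}
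\maketitle

\begin{abstract}
We study the nonlinear collisionless Vlasov equations near a Maxwellian, in a periodic box with a uniform magnetic field along one axis. At the linear level, modes that vary along the field are Landau damped, while the transverse modes oscillate forever as Bernstein waves. We prove that the damping survives the nonlinear coupling to the undamped modes. For analytic perturbations of size $\eps$, the part of the electric field that varies along the magnetic field is bounded by $C\eps e^{-\lambda t}$ up to time $\exp(c\eps^{-1/8})$. No condition is imposed on the Bernstein modes of the data. The theorem covers the Coulomb interaction when the data depend on the parallel coordinate and on one transverse coordinate. It covers fully three-dimensional data when the interaction is regularized at short distances. The proof follows complex trajectories of the transverse flow, which is treated non-perturbatively. In the Coulomb case it rests on a bound, uniform in time, for the charge that a particle meets along its path.
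\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

This paper concerns a single species of charged particles in a periodic box, immersed in a constant magnetic field directed along $e_3$. The distribution function $f=\mu+h$ is close to the Maxwellian $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ and solves
\begin{equation}\label{VP}
\left\{
\begin{array}{l}
\partial_t f+v\cdot\nabla_x f+(E+\omega_c\, v\times e_3)\cdot\nabla_v f=0,\qquad (x,v)\in\T^3\times\R^3,\\[2pt]
E=-\nabla_x W*\rho,\qquad \rho=\int_{\R^3}h\,dv,\\[2pt]
f(0)=f_{in}.
\end{array}\right.
\end{equation}
Here $\omega_c>0$ is the cyclotron frequency and $\widehat W(0)=0$. We write $x=(x_\perp,z)$ and $v=(v_\perp,v_z)$, and we separate the field according to its dependence on $z$:
\[
E=E_0(t,x_\perp)+E_{\neq},\qquad E_{\neq}=\sum_{n\neq0}E_n(t,x_\perp)e^{inz}.
\]

When $\omega_c=0$, Landau \cite{Landau} found that the linearized equations make the electric field decay. Caglioti and Maffei \cite{CM} constructed nonlinear solutions with this behavior. Mouhot and Villani \cite{MV} proved that every small analytic perturbation of a stable equilibrium is damped. Their theorem was extended to Gevrey classes in \cite{BMM,GNR,IPWW}. High regularity is needed because of plasma echoes; see \cite{Bed}.

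For $\omega_c>0$, Bernstein \cite{Bernstein} observed that modes with $k_z=0$ are not damped. Bedrossian and Wang \cite{BW} made the linear theory rigorous. They proved that modes with $k_z\neq0$ are Landau damped, and that each mode with $k_z=0$ is a sum of infinitely many standing waves. Charles, Despr\'es, Rege and Weder \cite{CDRW} gave a spectral description of these waves. The preprint \cite{Ma} concerns cyclotron damping for a different, electromagnetic, model under additional hypotheses. We know of no damping theorem for the nonlinear problem \eqref{VP} in the presence of Bernstein modes.

The nonlinear problem differs from the unmagnetized one in a basic way. The field $E_0$ keeps its initial size $\eps$, so after a time of order $\eps^{-1}$ it can no longer be treated as a perturbation of the gyration. The flow it generates in $(x_\perp,v_\perp)$ is unknown and may be chaotic. The existing proofs need a profile that stays bounded in a Gevrey space, whereas here transverse gradients may grow exponentially. Echoes are then amplified exponentially instead of linearly in time. The possibility that transverse advection undoes phase mixing along the field has also been discussed in plasma turbulence \cite{Sch}.

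We show that the damping nevertheless persists far beyond the time $\eps^{-1}$. We treat two settings.
\begin{itemize}
\item[(C)] \emph{Coulomb interaction.} Here $\widehat W(k)=\omega_p^2|k|^{-2}$ with any $\omega_p>0$, and $f_{in}$ does not depend on $x_2$. All three velocity components are kept, and so are the Bernstein modes at every cyclotron harmonic.
\item[(R)] \emph{Regularized interaction.} Here $\widehat W$ is even, $0\le\widehat W(k)\lesssim|k|^{-2}\brak{k_\perp}^{-2}$, and $f_{in}$ may depend on all variables. An example is $\widehat W(k)=\omega_p^2|k|^{-2}(1+a^2|k|^2)^{-1}$, the Coulomb potential softened below an arbitrary length $a>0$.
\end{itemize}

\begin{theorem}[Nonlinear damping]\label{thm}
Assume \textup{(C)} or \textup{(R)}, and let $\lambda_1>0$. There are constants $\eps_0,\lambda,c,C>0$, depending only on $\omega_c$, $W$ and $\lambda_1$, with the following property. Let $f_{in}=\mu(1+u)$, where $u$ is real, extends holomorphically to $\{|\Im x_j|,|\Im v_j|<\lambda_1\}$, and satisfies $|u|\le\eps\le\eps_0$ there. Put
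\[
T_*=\exp\big(c\,\eps^{-1/8}\big).
\]
Then \eqref{VP} has a unique smooth solution on $[0,T_*]$ that decays rapidly in $v$ together with its derivatives. For $0\le t\le T_*$ it satisfies:
\begin{itemize}
\item Landau damping of the $z$-dependent modes: for every $n\neq0$,
\begin{equation}\label{LD}
\norm{E_n(t)}_{L^\infty}\le C\eps\, e^{-\lambda|n|(1+t)};
\end{equation}
\item control of the transverse dynamics:
\begin{equation}\label{TR}
\norm{E_0(t)}_{L^\infty}\le C\eps,\qquad \norm{\nabla_{x,v}f(t)}_{L^\infty}\le C(1+t)\exp\big(\eps^{1/8}t\big);
\end{equation}
\item scattering to the transport by $E_0$: there is a solution $f^\flat$ of
\[
\partial_tf^\flat+v\cdot\nabla_xf^\flat+(E_0+\omega_c\,v\times e_3)\cdot\nabla_vf^\flat=0
\]
such that
\begin{equation}\label{SC}
\norm{f(t)-f^\flat(t)}_{L^\infty}\le C\eps\,e^{-\lambda t}.
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
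The rate $\lambda$ does not depend on $\eps$. By the time $T_*$, the field $E_{\neq}$ is therefore doubly exponentially small in $\eps^{-1/8}$. In case (C), Gauss's law turns \eqref{LD} into $|\hat\rho(t,k)|\lesssim\eps|k|e^{-\lambda|k_z|(1+t)}$ for $k_z\ne0$.
\end{remark}

\begin{remark}
No decay of $E_0$ can be expected. In case (C), let $g$ be analytic, periodic, non-constant and close to $1$. The function $\mu(v)e^{-\phi(x_1)}g(x_1+v_2/\omega_c)$ is stationary provided
\[
-\phi''=\omega_p^2\Big(e^{-\phi}\int g(x_1+v_2/\omega_c)\mu(v)\,dv-1\Big),
\]
and this equation has a small non-constant solution.
\end{remark}

\begin{remark}[What is not proved]
The theorem is not global in time. With $\gamma=\eps^{1/8}$, the proof gives up an amount of order $\gamma$ of the radius of analyticity in $v_z$ each time $t$ doubles. This pays for the stretching of echoes by the transverse flow. We do not know whether the damping eventually fails, and we have not optimized the exponent $1/8$. The Coulomb interaction with fully three-dimensional data also remains open. The main missing ingredient there is a substitute for Lemma \ref{lem:trace} in two transverse dimensions.
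\end{remark}

\begin{remark}[The method]
There are three main steps.

First, we write Duhamel's formula around the exact flow of $E_0$. In the echo term, the velocity derivative is moved from $h(s)$ onto the flow between the times $s$ and $t$. It then costs $e^{\gamma(t-s)}$ instead of $e^{\gamma s}$, and a logarithmic decrease of the radius in $v_z$ absorbs this loss. Meanwhile the transverse radius of analyticity is allowed to shrink like $e^{-\gamma t}$, which is much slower than the decay of $E_{\neq}$.

Second, the stretching rate of the transverse flow has to stay small for an exponentially long time. For the Coulomb interaction it is governed by the charge density, for which we have no uniform bound in $L^\infty$. We show that the conserved quantities do control the \emph{time integral} of the density along every trajectory.

Third, the $z$-dependent field is measured in the same time-integrated norm.

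Several tools are borrowed. Analytic weights that follow the phase mixing and decrease in time go back to \cite{MV,BMM,GNR}. The use of complex characteristics to propagate analyticity is due to Bardos and Benachour \cite{BB}. The free energy is attributed to Newcomb in \cite{Bernstein}. Integrating the field along a trajectory is the idea behind \cite{Pf,Schaeffer}, and the multiplier in Lemma \ref{lem:trace} resembles the one-dimensional interaction functional of Bony \cite{Bony}. The linear Volterra kernel and its stability are those of \cite{Bernstein,BW}.
\end{remark}

\subsection{Notation}

Tori have period $2\pi$ and total measure one, and $\brak v=(1+|v|^2)^{1/2}$. We write $y=(x_\perp,v_\perp)$ and $\mu(v)=\mu_\perp(v_\perp)\mu_\parallel(v_z)$. A subscript $n$ denotes the $n$-th Fourier coefficient in $z$. On such a coefficient, $\nabla$ means $(\nabla_\perp,in)$ and $*$ means convolution on $\T^2$. Convolution in time is written $*_t$, and $\cL$ is the Laplace transform. We set
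\[
Jv_\perp=(v_2,-v_1),\qquad R(t)=e^{t\omega_cJ},\qquad S(t)=\int_0^tR(s)\,ds .
\]
Thus $R$ is a rotation, $|S(t)|\le|t|$, and $|S(t)|\lesssim\min(|t|,1)$.

Constants implicit in $\lesssim$ depend only on $\omega_c$ and $W$. Constants written $C_*$ may also depend on $\lambda_1$ and on the numbers $N,\lambda_0$ fixed in \S\ref{sec:boot}. Throughout, $\eps$ is small in terms of all of these.

\section{Trajectories and Volterra equation reduction}

\subsection{The interaction and the free energy}\label{sec:prelim}

In case (C) the solution does not depend on $x_2$, so we may set $\widehat W(k)=0$ for $k_2\neq0$. In both cases the kernels $W_n(x_\perp)=\sum_{k_\perp}\widehat W(k_\perp,n)e^{ik_\perp\cdot x_\perp}$ then satisfy, uniformly in $n\in\Z$ and $N\ge1$,
\begin{equation}\label{K}
\norm{\nabla W_n}_{L^\infty}\lesssim1,\qquad \int_{\T^2}|\nabla^2W_n|\lesssim1,\qquad \sum_{k:\ k_z=n,\ |k|>N}|k|^2\widehat W(k)^2\lesssim N^{-1}.
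\end{equation}
The middle integral is the mass of a measure. In case (C), the first two bounds hold because $W_0'$ is a sawtooth function and, for $n\ne0$, $W_n$ is the periodization of $\pi\omega_p^2|n|^{-1}e^{-|n||x_1|}$. The third is a direct summation. In case (R), the first and third bounds follow by summation. The Hausdorff--Young inequality gives the second in the stronger form
\begin{equation}\label{KR}
\norm{\nabla^2W_n}_{L^{7/3}}\lesssim1 .
\end{equation}

Fix an even $\chi\in C_c^\infty(\R)$ with $0\le\chi\le1$ and $\chi=1$ near $0$. Until \S\ref{sec:end} we replace $\widehat W(k)$ by $\widehat W(k)\prod_{i=1}^3\chi(k_i/j)$ with $j$ large. The bounds \eqref{K} and \eqref{KR} are preserved, and all our estimates will be uniform in $j$. The field is now a trigonometric polynomial in $x$. Hence \eqref{VP} has a global smooth positive solution with Gaussian decay in $v$ (see \cite{Dob}; the magnetic term is linear and preserves volume), and $E(t,\cdot)$ is entire.

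\begin{lemma}[Free energy]\label{lem:energy}
For all $t\ge0$,
\[
\int\brak v^2|h(t)|\,dx\,dv\lesssim\eps,\qquad\norm{E_0(t)}_{L^\infty}\lesssim\eps .
\]
\end{lemma}

\begin{proof}
Let $H=f\log(f/\mu)-f+\mu\ge0$. Mass, entropy and energy are conserved, so
\[
\int H\,dx\,dv+\frac12\sum_k\widehat W(k)|\hat\rho(k)|^2
\]
is constant in time. It is $O(\eps^2)$ initially, and $\widehat W\ge0$, so $\int H\lesssim\eps^2$ for all times. Young's inequality gives $\alpha h\le H+\mu(e^\alpha-1-\alpha)$ for real $\alpha$. Taking $\alpha=\eps\brak v^2\operatorname{sgn}h$ and integrating proves the first bound. The second follows from \eqref{K}.
\end{proof}

Let $\Phi_{s,t}$ be the map that sends the state at time $t$ to the state at time $s$ for the \emph{transverse flow}
\begin{equation}\label{flow}
\dot X=V,\qquad \dot V=\omega_cJV+E_0(s,X).
\end{equation}
It preserves Lebesgue measure. For real $y$ and a given time $t$ we write $(X^0,V^0)(s)=\Phi_{s,t}(y)$. By Lemma \ref{lem:energy},
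\begin{equation}\label{speed}
\big||V^0(s)|-|v_\perp|\big|\lesssim\eps|t-s| .
\end{equation}

\subsection{Norms and the bootstrap}\label{sec:boot}

Call a real $C^2$ curve $X$ in the plane \emph{admissible} if $|\ddot X-\omega_cJ\dot X|\le1$. Constant curves, the curves $X^0$, and translates of admissible curves are admissible. For $g=g(t,x_\perp)$ define
\[
\norm g_T=\sup_{X,I}\ |I|^{-1/2}\int_I|g(s,X(s))|\,ds .
\]
The supremum is over admissible curves $X$ and intervals $I\subset[0,T]$ of length at most one. We have $\norm g_T\le\norm g_{L^\infty}$ and $\norm{K*g}_T\le\norm K_{L^1}\norm g_T$. Let $X$ be admissible, $0\le s\le t\le T$ and $\kappa>0$. Cutting $[s,t]$ into intervals of length $\min(1,1/\kappa)$ gives
\begin{equation}\label{M}
\int_s^td^{\,i}e^{-\kappa d}\,|g(s',X(s'))|\,ds'\lesssim\kappa^{-i}\big(\kappa^{-1}+\kappa^{-1/2}\big)\norm g_T,\qquad i=0,1,
\end{equation}
where $d$ stands for either $t-s'$ or $s'$.

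We now fix the parameters. The number $N$ is a large constant depending only on $\omega_c$ and $W$. It is chosen in \S\ref{sec:lin}. By Lemma \ref{lem:disp}, there is $\lambda_*>0$ such that the resolvent kernels $\cR_k$ of the linearized problem satisfy
\begin{equation}\label{res}
|\cR_k(t)|\le C_*e^{-\lambda_*|k_z|t}\qquad\text{for }|k|\le N,\ k_z\ne0 .
\end{equation}
We take $j$ so large that the truncation leaves these finitely many modes unchanged. Set
\begin{gather*}
\lambda_0=\tfrac14\min(1,\lambda_1,\lambda_*),\qquad\gamma=\eps^{1/8},\qquad r_0=\eps^{4/5},\qquad T_*=e^{\lambda_0/(6\gamma)},\\
r(t)=r_0e^{-\gamma t},\qquad\lambda(t)=2\lambda_0-5\gamma\log(1+t),\qquad A_n(t)=e^{\lambda(t)|n|(1+t)+\gamma t}.
\end{gather*}
The functions $r(t)$ and $\lambda(t)$ are the radii of analyticity across and along the magnetic field. On $[0,T_*]$ we have $\lambda_0\le\lambda(t)\le2\lambda_0$. For $s\le t\le T_*$ and $n\ne0$,
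\begin{gather}
A_n(t)\le e^{3\lambda_0|n|(t-s)}A_n(s),\label{Aratio}\\
(\lambda(s)-\lambda(t))(1+t)\ge5\gamma(t-s),\qquad(\lambda(s)-\lambda(t))(1+s)\ge2\gamma\min(t-s,1).\label{margin}
\end{gather}
The last inequality holds because $p\log(1+(t-s)/p)$ increases with $p\ge1$.

If $Q(t,\cdot)$ is holomorphic on $\{|\Im x_\perp|<r(t)\}$, we define for real $x_\perp$
\[
Q^*(t,x_\perp)=\sup\big\{|Q(t,x_\perp+\xi)|:\ \xi\in\C^2,\ |\xi|<r(t)\big\}.
\]
Then $(K*Q)^*\le|K|*Q^*$. The quantities to be controlled are
\[
b=(\nabla E_0)^*,\qquad a_n=A_nE_n^*,\qquad a=\sum_{n\ne0}a_n,\qquad\cA(T)=\sum_{n\ne0}\norm{a_n}_T .
\]

\begin{proposition}[Bootstrap]\label{prop:boot}
Let $T\le T_*$ and suppose that
\begin{equation}\label{boot}
\norm b_T\le\gamma^2,\qquad\cA(T)\le\eps^{19/20}.
\end{equation}
Then $\norm b_T\lesssim\eps^{4/15}$ and $\cA(T)\le C_*\eps$.
\end{proposition}

Since $4/15>1/4$, both conclusions improve on \eqref{boot}. From here through \S\ref{sec:lin} we assume \eqref{boot}, we write $\cA=\cA(T)$, and all times lie in $[0,T]$.

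\subsection{Complex trajectories}

The solution will be compared with the transverse Maxwellian carried by the flow \eqref{flow}. Define
\[
F(t,y)=\mu_\perp(V^0(0)),\qquad G=|F-\mu_\perp|+r_0F^{9/10}+r_0e^{-|v_\perp|},\qquad m(t,x_\perp)=\int_{\R^2}G\,dv_\perp .
\]

Let $0\le\tau\le t$, let $y$ be real, and let $\xi\in\C^2$ with $|\xi|<r(t)$. For $\tau\le s\le t$, let $(X,V)(s)$ be the complex solution of \eqref{flow} that equals $(x_\perp+\xi,v_\perp)$ at time $t$. For $s\le\tau$, continue it as the transverse part of a characteristic $(X,V,Z,V_z)$ of the full equation \eqref{VP}, with
\begin{equation}\label{contour}
(Z,V_z)(\tau)=(z,v_z),\qquad\Im v_z=\beta,\quad\Im z=(1+\tau)\beta,\quad|\beta|<\lambda(\tau).
\end{equation}

\begin{lemma}\label{lem:traj}
This trajectory exists down to $s=0$ and satisfies
\begin{align}
&|X(s)-X^0(s)|<r(s),&&|V(s)-V^0(s)|\le r_0&&(0\le s\le t),\label{tperp}\\
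&|\Im Z(s)|<\lambda(s)(1+s),&&|V_z(s)-v_z|\le r_0&&(0\le s\le\tau).\label{tpar}
\end{align}
The function $f(\tau)$ extends holomorphically near the point $p=(X(\tau),V(\tau),z,v_z)$, and
\begin{align}
|f(\tau,p)-F(t,y)\mu_\parallel(v_z)|&\lesssim r_0F(t,y)^{9/10}e^{-|\Re v_z|},\label{fF}\\
|h(\tau,p)|&\lesssim e^{2\gamma(t-\tau)}G(t,y)e^{-|\Re v_z|}.\label{hG}
\end{align}
Along the part of the trajectory between $\tau$ and $t$, the flow \eqref{flow} satisfies
\begin{equation}\label{jac}
\Big|\frac{\partial X(t)}{\partial V(\tau)}\Big|\lesssim(t-\tau)e^{\gamma(t-\tau)}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that the two strict inequalities in \eqref{tperp} and \eqref{tpar} hold at all times $s'>s$ for which they are asserted. At such times,
\[
|E_0(s',X)-E_0(s',X^0)|\le r(s')\,b(s',X^0),
\]
and, if $s'\le\tau$,
\begin{equation}\label{Ene}
|E_{\neq}(s',X,Z)|\le e^{-\gamma s'}a(s',X^0).
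\end{equation}
So the transverse forces on the trajectories $X$ and $X^0$ differ by at most $r(s')\Theta(s',X^0(s'))$, where $\Theta=b+a/r_0$. By \eqref{boot}, $\norm\Theta_T\le2\eps^{3/20}$, which is much smaller than $\gamma$. The two trajectories have the same velocity at time $t$. Duhamel's formula therefore gives
\[
|X(s)-X^0(s)|\le|\xi|+C\int_s^t\min(s'-s,1)\,r(s')\,\Theta(s',X^0(s'))\,ds'\le|\xi|+C\norm\Theta_T\int_s^tr(s')\,ds'.
\]
For the second inequality, use $\min(s'-s,1)\le t-s$ if $t-s\le1$. Otherwise cut $[s,t]$ into intervals of length between $1/2$ and $1$. The right side is less than $r(t)+\gamma\int_s^tr=r(s)$. In the same way, \eqref{M} gives $|V(s)-V^0(s)|\lesssim r_0\gamma^{-1}\norm\Theta_T$, which is much smaller than $r_0$.

The field $E_0$ has no $z$-component. For $s\le\tau$, \eqref{Ene} and \eqref{M} thus give $|V_z(s)-v_z|\lesssim\gamma^{-1}\cA$, which is much smaller than $r_0$, and
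\[
|\Im Z(s)-(1+s)\beta|\le\int_s^\tau(s'-s)e^{-\gamma s'}a(s',X^0(s'))\,ds'\lesssim\gamma^{-2}\cA\min(\tau-s,1).
\]
Since $\gamma^{-2}\cA$ is much smaller than $\gamma$, the second inequality in \eqref{margin} yields $|\Im Z(s)|<\lambda(s)(1+s)$. Both strict inequalities therefore hold at time $s$ as well. The force is bounded while they hold, so by continuity they persist down to $s=0$.

At $s=0$ the trajectory lies in the domain of $u$. The backward flow depends holomorphically on its starting point, and so $f(\tau)$ extends holomorphically, with
\[
f(\tau,p)=\mu_\perp(V(0))\mu_\parallel(V_z(0))(1+O(\eps)).
\]
For real $w$ and complex $|\zeta|\le r_0$ we have $|\mu_\perp(w+\zeta)-\mu_\perp(w)|\lesssim r_0\mu_\perp(w)^{9/10}$. The analogous bound for $\mu_\parallel$ holds on the strip $|\Im v_z|\le1$. This proves \eqref{fF}. Next, \eqref{tperp} and \eqref{speed} give
\[
|\mu_\perp(V(\tau))-\mu_\perp(v_\perp)|\lesssim\big(r_0+\eps(t-\tau)\big)e^{\gamma(t-\tau)-|v_\perp|}\lesssim r_0e^{2\gamma(t-\tau)-|v_\perp|},
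\]
because $\eps/\gamma\le r_0$. Together with \eqref{fF} this proves \eqref{hG}.

Finally, the matrix $D(s)=\partial X(s)/\partial V(\tau)$ solves
\[
D(s)=S(s-\tau)+\int_\tau^sS(s-s')\nabla E_0(s',X(s'))D(s')\,ds'.
\]
We have $\int_\tau^tb(s',X^0(s'))\,ds'\le\gamma^2(1+t-\tau)$, so Gronwall's inequality gives \eqref{jac}.
\end{proof}

\subsection{The equation for the density}

Let $\Psi_{s,t}(x,v)=(\Phi_{s,t}(y),\,z-(t-s)v_z,\,v_z)$ be the six-dimensional flow of the field $E_0$. Since $\nabla_v\mu=-v\mu$, Duhamel's formula reads
\[
h(t)=h(0)\circ\Psi_{0,t}+\int_0^t\big[E_0\cdot v\mu+E_{\neq}\cdot v\mu-\nabla_v\cdot(E_{\neq}h)\big](s)\circ\Psi_{s,t}\,ds .
\]
The term $E_0\cdot v\mu$ does not depend on $z$. Hence for $n\ne0$,
\begin{equation}\label{volterra}
\rho_n=\rho_n^{in}+\rho_n^{lin}-\nabla\cdot P_n .
\end{equation}
Here, with $(X,V)(s)=\Phi_{s,t}(x_\perp,v_\perp)$,
\begin{align}
\rho^{in}(t,x)&=\int(\mu u)\circ\Psi_{0,t}\,dv,\notag\\
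\rho_n^{lin}(t,x_\perp)&=\int_0^t\!\!\int e^{-in(t-s)v_z}\,E_n(s,X(s))\cdot(V(s),v_z)\,\mu_\perp(V(s))\mu_\parallel(v_z)\,dv\,ds,\label{rholin}\\
P(t,x)&=\int_0^t\!\!\int M\,(E_{\neq}h)(s)\circ\Psi_{s,t}\,dv\,ds,\qquad M=\begin{pmatrix}\partial X(t)/\partial V(s)&0\\0&t-s\end{pmatrix}.\notag
\end{align}
To obtain the last term of \eqref{volterra}, test the corresponding part of the density against a function $\varphi(x)$. Change variables by the volume-preserving map $\Psi_{s,t}$ and integrate by parts in the velocity at time $s$. The derivative falls on $\varphi$ composed with the forward flow, which produces $\nabla\varphi\cdot M$.

By Lemma \ref{lem:traj}, the three functions $\rho_n^{in}$, $\rho_n^{lin}$ and $P_n$ extend holomorphically to $|\Im x_\perp|<r(t)$ by the same formulas. We write
\[
E_n=E_n^{in}+E_n^{lin}+E_n^{nl}
\]
for the fields generated by the three terms in \eqref{volterra}. The corresponding weighted quantities are $a_n^{in}=A_n(E_n^{in})^*$, and likewise $a_n^{lin}$ and $a_n^{nl}$.

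\section{Transverse modes: the $k_z=0$ case}

In this section we prove the first conclusion of Proposition \ref{prop:boot}. We use no information on the transverse dynamics beyond the free energy and the conservation of volume.

\subsection{Moments}

\begin{lemma}\label{lem:mom}
We have $G\lesssim1$ and
\[
\int\brak{v_\perp}^{3/2}G(t,y)\,dy\lesssim r_0,\qquad\norm{m(t)}_{L^\infty}\lesssim r_0(1+t)^2 .
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:traj} with $\tau=t$, $\xi=0$ and $\beta=0$. Since $f_{in}\ge\mu/2$, the velocity bounds in \eqref{tperp} and \eqref{tpar} show that $f(t,x,v)\gtrsim F(t,y)^{11/10}$ for $|v_z|\le1$. By Lemma \ref{lem:energy}, $\int\brak{v_\perp}^2F^{11/10}dy\lesssim1$. By conservation of volume, $\int F^{3/10}dy=\int\mu_\perp^{3/10}dy$. H\"older's inequality now gives
\[
\int\brak{v_\perp}^{3/2}F^{9/10}\,dy\le\Big(\int\brak{v_\perp}^2F^{11/10}\,dy\Big)^{3/4}\Big(\int F^{3/10}\,dy\Big)^{1/4}\lesssim1 .
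\]
Integrating \eqref{fF} in $(z,v_z)$ gives
\[
|F-\mu_\perp|\le\int|h|\,dz\,dv_z+Cr_0F^{9/10}.
\]
The moment bound follows from this and Lemma \ref{lem:energy}.

For the last bound we use \eqref{speed}. If $\eps t\le1$, it gives $G\lesssim(r_0+\eps t)e^{-|v_\perp|}$. If $\eps t\ge1$, it gives $m\lesssim(\eps t)^2$.
\end{proof}

\subsection{The density along a trajectory}

The pointwise bound on $m$ grows in time and cannot close the bootstrap. In case (C) we replace it by the following estimate. It is the only place where we need the transverse problem to be one-dimensional, apart from the kernel bounds \eqref{K}.

\begin{lemma}\label{lem:trace}
Suppose that $E_0$ does not depend on $x_2$ and that $|E_0|\le1$. Let $g_0=g_0(x_1,v_\perp)$ be continuous, with
\[
0\le g_0\le1,\qquad\int\brak{v_\perp}^{3/2}g_0\,dx_1dv_\perp\le\delta\le1 .
\]
Put $g(s)=g_0\circ\Phi_{t_0,s}$. Then for every admissible curve $X$ and every interval $I=[t_0,t_0+\ell]$ with $\ell\le1$,
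\[
\int_I\int_{\R^2}g(s,X_1(s),v_\perp)\,dv_\perp\,ds\lesssim\delta^{1/3}\ell^{1/2}.
\]
\end{lemma}

\begin{proof}
Speeds change by at most $1$ on $I$, so the hypotheses persist up to a constant factor. After subdividing $I$, we may therefore assume that $\ell\le1/(10\omega_c)$. Let $\varphi$ be a smooth probability density on $\T$. By Fatou's lemma it suffices to prove that
\[
\mathcal I:=\int_I\int\varphi(x_1-X_1(s))\,g(s,x_1,v_\perp)\,dx_1\,dv_\perp\,ds\lesssim\delta^{1/3}\ell^{1/2}
\]
uniformly in $\varphi$.

\emph{Step 1: a single particle.} Let $(x_1(s),v_\perp(s))$ be a trajectory of \eqref{flow}. Put $d=x_1-X_1$ and $w=v_\perp-\dot X$. Then
\[
\dot d=w_1,\qquad|\dot w-\omega_cJw|\le2 .
\]
Let $\Sigma$ be the periodic function with $\Sigma'=\varphi-1$ and $\Sigma(0)=0$, so that $|\Sigma|\le2\pi$. For $\kappa>0$ let $\psi(p)=p/(\kappa^2+p^2)$. Then
\[
|\psi|\le\frac1{2\kappa},\qquad|\psi'(p)|\le\frac1{\kappa^2+p^2},\qquad0\le p\psi(p)\le1,
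\]
and $p\psi(p)\ge1/2$ for $|p|\ge\kappa$. Integrate the identity
\[
\frac d{ds}\big[\Sigma(d)\psi(w_1)\big]=(\varphi(d)-1)\,w_1\psi(w_1)+\Sigma(d)\psi'(w_1)\dot w_1
\]
over $I$. This gives
\begin{equation}\label{cross}
\int_I\varphi(d)\,\mathbf 1_{|w_1|\ge\kappa}\,ds\lesssim\ell+\frac1\kappa+\mathcal V,\qquad\mathcal V:=\int_I\frac{|\dot w_1|}{\kappa^2+w_1^2}\,ds .
\end{equation}

Let $w^0=w(t_0)$, and let $L$ be a large constant depending on $\omega_c$. On $I$ we have $|w-w^0|\le|w^0|/10+2$. There are three cases.
\begin{itemize}
\item If $|w^0|>L$ and $|w_2^0|\ge|w^0|/2$, then $|w_2|\ge L/4$ on $I$. Since $|\dot w_1-\omega_cw_2|\le2$, the function $w_1$ is monotone. Hence $\mathcal V\le\pi/\kappa$.
\item If $|w^0|>L$ and $|w_1^0|\ge|w^0|/2$, then $|w_1|\ge|w^0|/4$ on $I$, so that $|\dot w_1|\lesssim|w_1|$. Hence $\mathcal V\lesssim1/\kappa$.
\item If $|w^0|\le L$, then $|\dot w_1|\lesssim1$. Hence $\mathcal V\lesssim\ell/\kappa^2$.
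\end{itemize}

\emph{Step 2: summing over particles.} We sort the particles by their state at time $t_0$ and choose $\kappa$ separately for each group.

For $\Lambda=1,2,4,\dots$, consider the particles with $|w^0|>L$ and $\Lambda\le\brak{v_\perp(t_0)}<2\Lambda$. Their mass is at most $\delta\Lambda^{-3/2}$, and $|v_\perp|\le3\Lambda$ for them on $I$. At each time and position, the velocities with $|v_\perp|\le3\Lambda$ and $|w_1|<\kappa$ form a set of area $O(\kappa\Lambda)$. We use $g\le1$ on that set and \eqref{cross} off it. This group therefore contributes to $\mathcal I$ at most a constant times
\[
\ell\kappa\Lambda+\delta\Lambda^{-3/2}(\ell+\kappa^{-1}).
\]
With $\kappa=\delta^{1/2}\ell^{-1/2}\Lambda^{-5/4}$ this is $O(\delta^{1/2}\ell^{1/2}\Lambda^{-1/4})$, which is summable over $\Lambda$.

The remaining particles have $|w|\le2L$ on $I$ and mass at most $\delta$. By the same argument they contribute at most a constant times
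\[
\ell\kappa+\delta(\ell+\kappa^{-1}+\ell\kappa^{-2}).
\]
With $\kappa=\delta^{1/3}\ell^{-1/2}$ this is $O(\delta^{1/3}\ell^{1/2})$.
\end{proof}

\begin{proposition}\label{prop:m}
In both cases \textup{(C)} and \textup{(R)},
\begin{equation}\label{mbound}
\sup_{n\in\Z}\big\lVert\,|\nabla^2W_n|*m\,\big\rVert_T\lesssim r_0^{1/3},\qquad\norm b_T\lesssim r_0^{1/3}=\eps^{4/15}.
\end{equation}
\end{proposition}

\begin{proof}
Consider case (C). The function $F$ is constant along the flow \eqref{flow}. Hence \eqref{speed} gives $G(s)\lesssim G(t_0)\circ\Phi_{t_0,s}$ for $0\le s-t_0\le1$. Lemmas \ref{lem:mom} and \ref{lem:trace} then yield $\norm m_T\lesssim r_0^{1/3}$, and \eqref{K} gives the first bound.

In case (R), let $m_1=\int\brak{v_\perp}^{3/2}G\,dv_\perp$. For every $\Lambda>0$ we have $m\lesssim\Lambda^2+\Lambda^{-3/2}m_1$, and so $m\lesssim m_1^{4/7}$. Lemma \ref{lem:mom} gives $\norm{m(t)}_{L^{7/4}}\lesssim r_0^{4/7}$. The first bound follows from \eqref{KR} and H\"older's inequality.

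Finally, \eqref{hG} with $\tau=t$ and $\beta=0$ shows that the $z$-average $\rho_0$ of the density satisfies
\begin{equation}\label{rho0}
\rho_0^*\lesssim m .
\end{equation}
Therefore $b\lesssim|\nabla^2W_0|*m$, and the second bound follows from the first.
\end{proof}

\section{Landau damping modes}

We now estimate the three terms in \eqref{volterra}. Throughout, $n\ne0$.

\subsection{The initial data and the echoes}

\begin{lemma}\label{lem:in}
We have $\norm{a_n^{in}}_{L^\infty}\lesssim\eps e^{-\lambda_0|n|}$.
\end{lemma}

\begin{proof}
Let $(X,V)$ be the trajectory of Lemma \ref{lem:traj} with $\tau=0$. Substituting $z=z'+(1+t)v_z$ gives
\[
\rho_n^{in}(t,x_\perp+\xi)=\int e^{-inz'-in(1+t)v_z}\,(\mu u)\big(X(0),V(0),z'+v_z,v_z\big)\,dz'\,dv .
\]
Move the $v_z$ integration to the line $\Im v_z=-3\lambda_0\operatorname{sgn}n$. By \eqref{tperp},
\[
(\rho_n^{in})^*\lesssim\eps e^{-3\lambda_0|n|(1+t)}\int F^{9/10}\,dv_\perp .
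\]
Now use the first bound in \eqref{K}, the identity $\int F^{9/10}dy=\int\mu_\perp^{9/10}dy$, and $\gamma\le\lambda_0$.
\end{proof}

\begin{lemma}\label{lem:echo}
We have
\[
\sum_{n\ne0}\norm{a_n^{nl}}_T\lesssim\eps^{1/60}\cA,\qquad\sum_{n\ne0}\norm{a_n^{nl}(t)}_{L^\infty}\lesssim(1+t)^2\cA .
\]
\end{lemma}

\begin{proof}
The same substitution gives
\[
P_n(t,x_\perp+\xi)=\int_0^t\!\!\int e^{-inz'-in(1+t)v_z}\,M\,(E_{\neq}h)\big(s,X(s),V(s),z'+(1+s)v_z,v_z\big)\,dz'\,dv\,ds .
\]
The matrix $M$ does not depend on $z'$ or $v_z$. Fix $s$ and apply Lemma \ref{lem:traj} with $\tau=s$. For real $z'$, the point at which $E_{\neq}h$ is evaluated satisfies \eqref{contour} whenever $|\Im v_z|<\lambda(s)$. So the integrand is holomorphic in $v_z$ on this strip, and it decays exponentially in $\Re v_z$.

Move the contour to $\Im v_z=\beta$ and let $\beta\to-\lambda(s)\operatorname{sgn}n$. The exponential factor then has modulus $e^{-\lambda(s)|n|(1+t)}$. The first inequality in \eqref{margin} gives
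\[
A_n(t)\,e^{-\lambda(s)|n|(1+t)}\le e^{\gamma t-5\gamma|n|(t-s)}.
\]
We bound $M$ by \eqref{jac}, $E_{\neq}$ by \eqref{Ene}, and $h$ by \eqref{hG}. The exponentials combine to $e^{4\gamma(t-s)-5\gamma|n|(t-s)}$, and therefore
\[
A_n(t)P_n^*(t,x_\perp)\lesssim\int G(t,y)\int_0^t(t-s)\,e^{-\gamma|n|(t-s)}\,a(s,X^0(s))\,ds\,dv_\perp .
\]
The curve $X^0$ is admissible. By \eqref{M},
\[
A_nP_n^*\lesssim c_n\,\cA\,m,\qquad c_n=(\gamma|n|)^{-2}+(\gamma|n|)^{-3/2},\qquad\sum_{n\ne0}c_n\lesssim\gamma^{-2}.
\]
Since $E_n^{nl}=\nabla^2W_n*P_n$, we obtain $a_n^{nl}\lesssim c_n\cA\,|\nabla^2W_n|*m$. The first claim follows from \eqref{mbound}, because $\gamma^{-2}r_0^{1/3}=\eps^{1/60}$. The second follows from \eqref{K} and Lemma \ref{lem:mom}, because $\gamma^{-2}r_0\le1$.
\end{proof}

\subsection{The linear response}\label{sec:lin}

The term $\rho_n^{lin}$ is not small, and it is evaluated along the unknown flow $\Phi$. At high frequencies we use the derivative gained by $\nabla W$. At low frequencies we compare with the pure gyration.

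\begin{lemma}\label{lem:lin}
There is a constant $C_1$, depending only on $\omega_c$ and $W$, such that
\[
\norm{a_n^{lin}}_{L^\infty}\le C_1N^{-1/2}\norm{a_n}_T+C_*\big(\norm{a_n^{in}}_T+\norm{a_n^{nl}}_T+\eps\norm{a_n}_T\big).
\]
\end{lemma}

\begin{proof}
\emph{High frequencies.} In \eqref{rholin}, the integral in $v_z$ is explicit and is $O(e^{-n^2(t-s)^2/4})$. At the complex point $x_\perp+\xi$, \eqref{tperp} and \eqref{speed} give
\[
(1+|V(s)|)\,|\mu_\perp(V(s))|\lesssim e^{\gamma(t-s)-|v_\perp|}.
\]
By \eqref{Aratio}, $\lambda_0\le1/4$ and \eqref{M},
\[
A_n(t)(\rho_n^{lin})^*(t,x_\perp)\lesssim\int e^{-|v_\perp|}\int_0^te^{-(t-s)}a_n(s,X^0(s))\,ds\,dv_\perp\lesssim\norm{a_n}_T .
\]
The implicit constants do not depend on $N$ or $\lambda_0$. By the last bound in \eqref{K}, the part of $\nabla W_n$ with frequencies $|k|>N$ has $L^1$ norm $O(N^{-1/2})$. These frequencies therefore contribute at most $C_1N^{-1/2}\norm{a_n}_T$ to $a_n^{lin}$.

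\emph{Low frequencies.} Let $k=(k_\perp,n)$ with $|k|\le N$. Only real points are needed here. Changing variables by $\Phi_{s,t}$ gives
\[
\hat\rho^{lin}(t,k)=\int_0^t\!\!\int e^{-in(t-s)v_z-ik_\perp\cdot X_{t,s}(y)}\,E_n(s,x_\perp)\cdot v\,\mu(v)\,dx_\perp\,dv\,ds,
\]
where $X_{t,s}(y)$ is the position component of $\Phi_{t,s}(y)$. By Lemma \ref{lem:energy},
\[
X_{t,s}(y)=x_\perp+S(t-s)v_\perp+O(\eps(t-s)).
\]

Suppose first that we drop the error term. The phase is then $k_\perp\cdot x_\perp+\eta(t-s)\cdot v$, where $\eta(t)=(S(t)^{T}k_\perp,\,nt)$. One computes
\[
|\eta(t)|^2=\frac{2|k_\perp|^2}{\omega_c^2}(1-\cos\omega_ct)+n^2t^2,\qquad k\cdot\eta=\frac12\frac d{dt}|\eta|^2 .
\]
Recall that $\hat E=-ik\widehat W\hat\rho$ and $\int v\mu\, e^{-i\eta\cdot v}dv=-i\eta e^{-|\eta|^2/2}$. The resulting expression is therefore $K_k*_t\hat\rho(\cdot,k)$, where
\begin{equation}\label{kernel}
K_k=\widehat W(k)\,\Gamma_k',\qquad\Gamma_k(t)=\exp\Big(-\frac{|k_\perp|^2}{\omega_c^2}(1-\cos\omega_ct)-\frac{k_z^2t^2}2\Big).
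\end{equation}

We estimate the error after integrating in $v_z$. This gives
\[
\hat E^{lin}(\cdot,k)=K_k*_t\hat E(\cdot,k)+e_k,\qquad|e_k(t)|\le C_*\eps\int_0^t(t-s)e^{-n^2(t-s)^2/4}\norm{E_n(s)}_{L^1}\,ds .
\]
Constant curves are admissible. Hence \eqref{Aratio} and \eqref{M} yield $A_n|e_k|\le C_*\eps\norm{a_n}_T$.

Put $Q_k=\hat E^{in}(\cdot,k)+\hat E^{nl}(\cdot,k)+e_k$. Then $\hat E(\cdot,k)=Q_k+K_k*_t\hat E(\cdot,k)$. Solving this Volterra equation gives
\[
\hat E^{lin}(\cdot,k)=e_k+\cR_k*_tQ_k .
\]
By \eqref{res}, \eqref{Aratio} and $\lambda_*\ge4\lambda_0$,
\begin{align*}
A_n(t)\,|(\cR_k*_tQ_k)(t)|&\le C_*\int_0^te^{-\lambda_0(t-s)}A_n(s)|Q_k(s)|\,ds\\
&\le C_*\big(\norm{a_n^{in}}_T+\norm{a_n^{nl}}_T+\eps\norm{a_n}_T\big).
\end{align*}
In the last step we again used \eqref{M} on constant curves. There are $O(N^2)$ such values of $k_\perp$, and $|e^{ik_\perp\cdot\xi}|\le e^{Nr_0}\le2$. Summing over them proves the lemma.
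\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:boot}]
The bound on $b$ is \eqref{mbound}. Fix $N$ so that $C_1N^{-1/2}\le1/2$. This choice is not circular, since $C_1$ does not depend on $N$ or $\lambda_0$. Summing Lemmas \ref{lem:in}, \ref{lem:echo} and \ref{lem:lin} over $n$ gives
\[
\cA\le\tfrac12\cA+C_*\eps+C_*\eps^{1/60}\cA .
\]
Hence $\cA\le C_*\eps$ for small $\eps$.
\end{proof}

\subsection{Proof of Theorem \ref{thm}}\label{sec:end}

\emph{The truncated problem.} Only finitely many $a_n$ are non-zero, and they and $b$ are bounded on $[0,T_*]$. For bounded $g$ and $T\le T'$ we have
\[
\norm g_T\le\norm g_{T'}\le\norm g_T+(T'-T)^{1/2}\norm g_{L^\infty}.
\]
So $\norm b_T$ and $\cA(T)$ are continuous in $T$ and tend to zero as $T\to0$. By Proposition \ref{prop:boot}, \eqref{boot} holds with $T=T_*$, and $\cA(T_*)\le C_*\eps$.

The pointwise bounds in Lemmas \ref{lem:in}, \ref{lem:echo} and \ref{lem:lin} now give
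\begin{equation}\label{point}
E_n^*(t,x_\perp)\le C_*\eps(1+t)^2e^{-\lambda_0|n|(1+t)},\qquad0\le t\le T_* .
\end{equation}
This implies \eqref{LD} with $\lambda=\lambda_0/4$ and $c=\lambda_0/6$. Together with Cauchy's inequality on balls of radius $r(t)$, it also gives
\begin{equation}\label{Egrad}
\norm{E_{\neq}(t)}_{L^\infty}+r_0\norm{\nabla E_{\neq}(t)}_{L^\infty}\le C_*\eps\,e^{-\lambda_0t/2}.
\end{equation}

The first bound in \eqref{TR} is Lemma \ref{lem:energy}. For the second, let $(\mathbf X,\mathbf V)(s)$ be the real backward characteristic of \eqref{VP} that ends at $(x,v)$ at time $t$. Let $\partial$ be a derivative in $(x,v)$. By Lemma \ref{lem:traj} with $\tau=t$, the transverse part of $\mathbf X(s)$ lies within $r(s)$ of $X^0(s)$. The field $E_0$ acts only transversally, where $S$ is bounded. Hence
\[
|\partial\mathbf X(s)|\lesssim1+t+\int_s^t\vartheta(s')\,|\partial\mathbf X(s')|\,ds',\qquad|\partial\mathbf V(0)|\lesssim1+\int_0^t\vartheta(s')\,|\partial\mathbf X(s')|\,ds',
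\]
where $\vartheta(s)=b(s,X^0(s))+(1+s)\norm{\nabla E_{\neq}(s)}_{L^\infty}$. By \eqref{boot} and \eqref{Egrad}, $\int_0^t\vartheta\le2+\gamma^2t$. Gronwall's inequality gives
\[
|\partial\mathbf X(0)|+|\partial\mathbf V(0)|\lesssim(1+t)e^{\gamma t}.
\]
Since $|\nabla f_{in}|\le C_*$, this proves \eqref{TR}.

\emph{Removing the truncation.} Fix $\eps$. By \eqref{point}, \eqref{rho0} and Lemma \ref{lem:mom}, the fields are holomorphic and bounded on a fixed complex neighborhood of $\T^3$, uniformly in $j$ and $t\le T_*$. So every $(x,v)$-derivative of $f$ is bounded by a multiple of $e^{-|v|^2/4}$, uniformly in $j$. The equation then bounds $\partial_tf$ and its derivatives. By the Arzel\`a--Ascoli theorem, a subsequence converges as $j\to\infty$ to a smooth solution of \eqref{VP} on $[0,T_*]$. The limit satisfies \eqref{LD}, \eqref{TR} and \eqref{Egrad}.

If $\tilde f$ is another smooth rapidly decaying solution, with field $\tilde E$, then $f-\tilde f$ is transported by the characteristics of $f$ with source $(\tilde E-E)\cdot\nabla_v\tilde f$. Since $\norm{E-\tilde E}_{L^2}\lesssim\norm{\brak v^2(f-\tilde f)}_{L^2}$, Gronwall's inequality for the latter norm gives $f=\tilde f$.

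\emph{Scattering.} Let $f^\flat(t)=f(T_*)\circ\Psi_{T_*,t}$. Along the flow $\Psi$, the derivative of $f-f^\flat$ is $-E_{\neq}\cdot\nabla_vf$. By \eqref{Egrad} and \eqref{TR},
\[
\norm{f(t)-f^\flat(t)}_{L^\infty}\le C_*\eps\int_t^{T_*}(1+s)e^{\gamma s-\lambda_0s/2}\,ds\le C_*\eps\,e^{-\lambda_0t/4}.
\]
This is \eqref{SC}, and the proof is complete. \qed

\appendix
\section{The dispersion relation}

For the Coulomb interaction, the absence of zeros proved below is due to \cite{Bernstein,BW}. We include a short argument that covers every $\widehat W\ge0$. We use the Paley--Wiener theorem \cite[Chapter 2, Theorem 4.1]{GLS}: if $K\in L^1(\R_+)$ and $1-\cL[K](\zeta)\ne0$ for $\Re\zeta\ge0$, then the solution of $\cR=K+K*_t\cR$ belongs to $L^1(\R_+)$.

\begin{lemma}\label{lem:disp}
Let $k_z\ne0$ and $\widehat W(k)\ge0$, and let $K_k$ be given by \eqref{kernel}. There are $C_k,\lambda_k>0$ such that the solution of $\cR_k=K_k+K_k*_t\cR_k$ satisfies $|\cR_k(t)|\le C_ke^{-\lambda_kt}$.
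\end{lemma}

\begin{proof}
We may assume that $\widehat W(k)>0$. For $\alpha\ge0$, the Fourier coefficients of $e^{\alpha\cos\omega_ct}$ are non-negative. Hence $\Gamma_k(t)=\int e^{i\omega t}p(\omega)\,d\omega$, where $p$ is a convex combination of Gaussian densities centered at the cyclotron harmonics. In particular, $p$ is smooth, even and strictly positive.

The function
\[
D(\zeta)=1-\cL[K_k](\zeta)=1+\widehat W(k)\big(1-\zeta\cL[\Gamma_k](\zeta)\big)
\]
is entire, and it tends to $1$ as $|\zeta|\to\infty$ in the half-plane $\Re\zeta\ge-1$. For $\Re\zeta>0$,
\[
D(\zeta)=1+\widehat W(k)\int\frac{\omega^2}{\zeta^2+\omega^2}\,p(\omega)\,d\omega .
\]
This is positive if $\zeta$ is real, and has non-zero imaginary part otherwise. On the imaginary axis, $\Im D(i\omega)=-\pi\widehat W(k)\,\omega p(\omega)$ vanishes only at $\omega=0$, where $D(0)=1+\widehat W(k)$.

So $D$ has no zeros in some half-plane $\Re\zeta\ge-\lambda_k$ with $\lambda_k>0$. The Paley--Wiener theorem, applied to $e^{\lambda_kt}K_k$, gives $e^{\lambda_kt}\cR_k\in L^1$. Since $e^{\lambda_kt}K_k$ is bounded, the equation for $\cR_k$ shows that $e^{\lambda_kt}\cR_k$ is bounded too.
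\end{proof}

\end{document}
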